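\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{lemma}{Lemma}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}

\title{Non-uniqueness and self-similar solutions for the supercritical generalized Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the initial value problem on the line for
$$
u_t+u_{xxx}+(u^{p+1})_x=0,\qquad p\ge5 \text{ an integer}.
$$
We prove that uniqueness fails in $H^s$ for every $0\le s<\frac12-\frac2p$, that is, up to the scaling index. Each datum in a dense set has a continuum of solutions which conserve the mass and are smooth, with finite energy, for positive times. These solutions branch off self-similar solutions of finite energy. We construct infinitely many of the latter for each $p$, and we show that the conservation of energy makes all of them unstable.
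\end{abstract}

\section{Introduction}

This paper deals with uniqueness for the focusing generalized KdV equation
\begin{equation}\label{KdV}
\left\{\begin{array}{l}
u_t+u_{xxx}+(u^{p+1})_x=0\\
u(0)=u_0
\end{array}\right.
\end{equation}
for real functions on $\R_+\times\R$ and integers $p\ge5$. Throughout we write
$$
q=p+1,\qquad a=\frac2p,\qquad s_c=\frac12-a>0 .
$$
The flow conserves the mass $\int u^2$ and the energy
$$
E(u)=\int \frac{u_x^2}{2}-\frac{u^{q+1}}{q+1}\,dx .
$$

The dilations $S_\tau u(t,x)=\tau^{a/3}u(\tau t,\tau^{1/3}x)$, $\tau>0$, map solutions to solutions and preserve the norm of $\dot H^{s_c}$. A solution fixed by all of them is called self-similar. It can be written
\begin{equation}\label{self}
U(t,x)=\lambda^{-a}V(x/\lambda),\qquad \lambda=\lambda(t)=(3t)^{1/3},
\end{equation}
and its profile $V=V(y)$ satisfies
\begin{equation}\label{ode}
V'''=(y-qV^p)V'+aV .
\end{equation}
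We call a solution of \eqref{ode} on $\R$ a \emph{regular profile} if
\begin{equation}\label{reg}
|V^{(j)}(y)|\le C_j(1+|y|)^{-a-j}\quad\text{for all } j\ge0 .
\end{equation}
In that case $U(t)$ has finite energy for $t>0$, and its initial value is a homogeneous function
\begin{equation}\label{Phi}
\Phi(x)=\omega_\pm|x|^{-a},\qquad \pm x>0 .
\end{equation}

Kenig, Ponce and Vega \cite{KPV} proved that \eqref{KdV} is locally well-posed in $H^s$ for $s\ge s_c$. The dependence on the data stops being uniform at the index $s_c$ \cite{BKPSV}, but this says nothing about uniqueness. The functions \eqref{Phi} belong to the slightly larger space $\dot B^{s_c}_{2,\infty}$, in which Molinet and Ribaud \cite{MR} obtained well-posedness, and hence self-similar solutions, for small data. Molinet, Vento and Weissler \cite{MVW}, whose paper is our starting point, construct small self-similar solutions by a contraction argument which also covers fractional dispersion; see also \cite{CPS}. (For odd $p$, \eqref{KdV} is their equation with $\alpha=2$, up to a change of variables. For even $p$ the nonlinearity has the opposite sign.) The profiles obtained from the differential equation by Bona and Weissler \cite{BW} have an oscillating tail and infinite energy. Profiles of finite energy were computed by Dix and McKinney \cite{DM}. Koch \cite{K} constructed one for each real $p>4$ close enough to $4$, and Lan \cite{L} proved the stability of the corresponding blow-up.

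These results leave open what becomes of uniqueness for large critical data, and below the scaling index. For the heat equation, self-similar solutions have been a source of non-uniqueness since Haraux and Weissler \cite{HW}. Jia and \v Sver\'ak \cite{JS} showed, for the Navier-Stokes equations, how an unstable self-similar solution would lead to non-uniqueness for localized data. This scheme was carried out with a force in \cite{ABC}, and a recent result for the complex Ginzburg-Landau equation is given in \cite{DS}. For the periodic generalized KdV equation, very weak solutions which start from zero, and so do not conserve the mass, are constructed in \cite{GMPR}. We know of no earlier non-uniqueness result for \eqref{KdV}.

We realize the scheme of Jia and \v Sver\'ak for \eqref{KdV}, for every $p\ge5$, without a force and without numerical input. The difficult point in this scheme is to prove an instability, and we obtain it from a conservation law. A perturbation of size $\eps$ in the self-similar variables, made at time $t_0$, can lower the energy by an amount of order $\eps\, t_0^{-(1+2a)/3}$. Small dispersive waves have positive energy, so they cannot carry this deficit away, and the perturbation has to grow. Letting $t_0$ and $\eps$ tend to zero at matching rates produces a new solution with the same initial value. This argument needs a nonzero regular profile, which we find by shooting in \eqref{ode}.

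In the statements, an $H^1$ solution is a solution given by the $H^1$ theory of \cite{KPV}, and $|\cdot|_r$ is the norm of $L^r(\R)$.

\begin{theorem}\label{th1}
Let $p\ge5$ be an integer. There is a nonzero function $\Phi$ of the form \eqref{Phi} with the following property. Let $u_0$ be compactly supported, smooth away from the origin, and equal to $\Phi$ near the origin. Then for some $T>0$ the problem \eqref{KdV} has a continuum of distinct solutions on $[0,T]$, each of which satisfies:
\begin{enumerate}
\item $u\in C([0,T];H^s)$ for all $s<s_c$, $u$ is bounded in $B^{s_c}_{2,\infty}$, and $|u(t)|_2=|u_0|_2$ on $[0,T]$;
\item $u$ is an $H^1$ solution on $(0,T]$, and $u\in C^\infty((0,T]\times\R)$;
\item $|u(t)|_\infty\le Ct^{-a/3}$ and $|u_x(t)|_2\le Ct^{-(1+2a)/6}$.
\end{enumerate}
One can take for $\Phi$ the initial value of any self-similar solution with a nonzero regular profile.
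\end{theorem}

These solutions belong to $L^2(0,T;H^1)$ and have $u^q\in L^1((0,T)\times\R)$. So they solve the Cauchy problem in the usual weak sense and have Kato's smoothing property \cite{Ka}. The range of $s$ is sharp.

\begin{cor}\label{co}
Let $p\ge5$ and $s\ge0$, and consider the solutions of \eqref{KdV} in $C([0,T];H^s)$ which are $H^1$ solutions on $(0,T]$. If $s\ge s_c$, each datum has at most one. If $s<s_c$, the data which have a continuum of them for some $T>0$ are dense in $H^s$.
\end{cor}

Uniqueness also fails for the homogeneous data themselves, so the scaling symmetry of a datum need not pass to the solution.

\begin{theorem}\label{th2}
Let $p\ge5$, let $V$ be a nonzero regular profile, and let $U$ and $\Phi$ be as in \eqref{self} and \eqref{Phi}. Then \eqref{KdV} with $u_0=\Phi$ has a continuum of distributional solutions $U+w$ which are not self-similar, with
$$
w\in C([0,1];H^{s_c})\cap L^\infty_{loc}((0,1];H^1),\qquad w(0)=0 .
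$$
\end{theorem}

The profiles are supplied by our last theorem.

\begin{theorem}\label{th3}
For every integer $p\ge5$ there are infinitely many regular profiles. More precisely, for infinitely many $c>0$ there is one with $|y|^aV(y)\to c$ as $y\to-\infty$.
\end{theorem}

We end with two remarks. Under the symmetry $(t,x)\mapsto(-t,-x)$, the solutions of Theorem \ref{th1} become a continuum of $H^1$ solutions which blow up at the same time and have the same limit in $L^2$ at that time. Next, the construction of the profiles uses the focusing sign and the fact that \eqref{ode} is a local equation. We prove nothing about the defocusing or the fractional equation.

\section{Notation and linear estimates}

\subsection{Notation}

We write $X\lesssim Y$ for $X\le CY$, and $\langle y\rangle=(1+y^2)^{1/2}$. Note that $0<a\le2/5$, $ap=2$ and $a(q+1)=2+2a$. For a function $f(t,x)$ and $t>0$ we put
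$$
\tilde f(t,y)=\lambda^af(t,\lambda y),\qquad \lambda=(3t)^{1/3}.
$$
Then
$$
|\tilde f(t)|_2=\lambda^{-s_c}|f(t)|_2,\qquad E(\tilde f(t))=\lambda^{1+2a}E(f(t)),\qquad \widetilde{S_\tau f}(t)=\tilde f(\tau t).
$$

If $V$ is a regular profile, then $|\partial_x^jU|\lesssim(\lambda+|x|)^{-a-j}$ for each $j$. The equation then bounds all the derivatives of $U$ near any point $(0,x)$ with $x\ne0$. So $U$ is smooth up to $t=0$ away from the origin, and by scaling its initial value has the form \eqref{Phi}.

We use two known results.

\medskip\noindent\emph{Local theory} \cite{KPV}. Let $s\ge s_c$. Each point of $H^s$ has a neighborhood on which, for some $T>0$, \eqref{KdV} has a continuous solution map into $C([-T,T];H^s)$. The solutions obtained for different $s$ agree on their common interval. For $s>s_c$, the time $T$ depends only on the norm of the datum, and higher Sobolev regularity persists. An \emph{$H^1$ solution} is a function which, locally in time, is given by this flow with $s=1$. It conserves mass and energy and is determined by its value at one time.

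\medskip\noindent\emph{Gain of regularity} \cite[Theorem 1.2]{ILP}. Let $u$ be an $H^1$ solution on $[t_1,t_2]$ with $\int_0^\infty x^nu(t_1,x)^2dx<\infty$ for all $n$. Then each $\partial_x^ju$ is locally bounded on $(t_1,t_2]$ with values in $L^2_{loc}$. In particular $u$ is smooth for $t>t_1$.

\subsection{Linear estimates}

We need only one fact about the equation linearized at $U$,
\begin{equation}\label{lin}
W_t+W_{xxx}+(qU^pW)_x=0 .
\end{equation}

\begin{lemma}\label{linear}
Let $V$ be a regular profile. There is $\kappa\in(0,\frac{1+2a}3)$ such that $W=0$ is the only distributional solution of \eqref{lin} on $(0,\infty)\times\R$ with $|\tilde W(t)|_2\le t^\kappa$ for almost all $t>0$.
\end{lemma}

\begin{proof}
On compact time intervals, $B=qU^p$ is smooth with bounded derivatives. By the usual energy estimates, \eqref{lin} and its adjoint are well-posed in each $H^j$, $j\ge0$. By duality, a weak solution in $L^\infty_tL^2_x$ is the one given by this flow. For $\varphi=1$ and for $\varphi=\arctan x$,
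\begin{equation}\label{katolin}
\frac d{dt}\int\varphi W^2+3\int\varphi'W_x^2=\int(\varphi'''+\varphi'B-\varphi B_x)W^2 .
\end{equation}
Let $\mathcal M$ be the bounded operator $\tilde W(1)\mapsto\tilde W(2)$ on $L^2$. By scaling, it maps $\tilde W(2^j)$ to $\tilde W(2^{j+1})$ for all $j\in\mathbb Z$.

Suppose that $W_n(1)\rightharpoonup0$ in $L^2$. By \eqref{katolin} with $\varphi=\arctan x$, the sequence $W_n$ is bounded in $L^2(1,2;H^1_{loc})$, while $\partial_tW_n$ is bounded in $H^{-3}$. The Aubin-Lions lemma gives $W_n\to0$ in $L^2(1,2;L^2_{loc})$. Since $B_x$ tends to zero at spatial infinity, \eqref{katolin} with $\varphi=1$ gives $|W_n(2)|_2^2-|W_n(1)|_2^2\to0$.

It follows that $\mathcal M^*\mathcal M-\rho^2$ is compact, where $\rho=2^{-s_c/3}<1$. By the polar decomposition, $\mathcal M$ is a compact perturbation of an operator of norm at most $\rho$. Its spectrum is therefore discrete in $\{|z|>\rho\}$. Choose $\kappa\in(0,\frac{1+2a}3)$ so that the circle $|z|=2^\kappa$ misses the spectrum. Then $2^{-\kappa}\mathcal M$ has no spectrum on the unit circle, so it has no nonzero bounded orbit indexed by $\mathbb Z$. The sequence $2^{-\kappa j}\tilde W(2^j)$ is such a bounded orbit, and hence vanishes.
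\end{proof}

\section{Construction of the profiles}

In this section we prove Theorem \ref{th3}. We shoot from $y=-\infty$ along the solutions without oscillating tail. For the linear part of \eqref{ode}, the integral used below is the generalized Scorer function of \cite{K}.

\begin{lemma}\label{family}
For each $c\ge0$ there is a maximal solution $V_c$ of \eqref{ode}, on an interval $(-\infty,y_c)$, such that for all $j\ge0$
$$
V_c^{(j)}(y)=c\,\frac{\Gamma(a+j)}{\Gamma(a)}|y|^{-a-j}+O(|y|^{-1-j})\quad\text{as }y\to-\infty .
$$
Moreover $V_0=0$, the set $\{(c,y):y<y_c\}$ is open in $[0,\infty)\times\R$, and $V_c^{(j)}(y)$ is continuous on it.
\end{lemma}

\begin{proof}
Consider the equation
$$
f(\xi)=\frac{c}{\Gamma(a)}\xi^{a-1}e^{-\xi^3/3}-\int_0^\xi\Bigl(\frac\sigma\xi\Bigr)^{1-a}e^{(\sigma^3-\xi^3)/3}f^{*q}(\sigma)\,d\sigma
$$
in the convolution algebra on $\R_+$ with norm $\|f\|=\int_0^\infty|f|e^{-\Lambda\xi}d\xi$. The first term has norm at most $c\Lambda^{-a}$. The integral operator acting on $f^{*q}$ has kernel at most $1$, hence norm at most $1/\Lambda$. For $c$ in a bounded set and $\Lambda$ large, the right side is thus a contraction of the unit ball. Its fixed point is continuous in $c$ and does not change when $\Lambda$ is increased.

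The integral term is at most $e^{\Lambda\xi}$ in modulus. So $V_c(y)=\int_0^\infty e^{y\xi}f(\xi)\,d\xi$, defined for $y<-\Lambda$, has the stated expansion. Finally $(\xi f)'=af-\xi^3f-\xi f^{*q}$, and the Laplace transform of this identity is \eqref{ode}. We continue $V_c$ to the right by the differential equation.
\end{proof}

Let $\mathcal C$ be the set of those $c>0$ for which $V_c$ is a regular profile. We must show that $\mathcal C$ is infinite.

With a solution $V$ of \eqref{ode} we associate
\begin{align*}
G&=V''+V^q, & H&=\frac{V'^2}2-\frac{yV^2}2+\frac{V^{q+1}}{q+1}+\beta V,\\
\beta&=yV-G, & F&=yV'^2+\frac{2yV^{q+1}}{q+1}-G^2+2aVV' .
\end{align*}
Then $G'=aV+yV'$, and differentiation gives
\begin{gather}
V''=yV-V^q-\beta,\qquad \beta'=(1-a)V,\qquad H'=(\tfrac12-a)V^2,\label{id}\\
F'=(1+2a)\Bigl(V'^2-\frac{2V^{q+1}}{q+1}\Bigr).\label{idF}
\end{gather}
Suppose that $q$ is odd, or that $V$ is bounded below. On a bounded interval, $H+\beta^2+C$ then dominates $V'^2+|V|^{q+1}+\beta^2$, and Gronwall's lemma applies to it. So $y_c=\infty$ in both cases.

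The first observation is that a positive maximum is higher than everything to its left, and that this forces it to be large.

\begin{lemma}\label{record}
Let $V$ solve \eqref{ode} on $[0,y_0]$, with $y_0>0$ and $V(y_0)=\sigma\ell$, where $\ell>0$ and $\sigma=\pm1$.
\begin{enumerate}
\item If $V'(y_0)=0$ and $\sigma V''(y_0)\le0$, then $\sigma V\le\ell$ on $[0,y_0]$.
\item If $\sigma V\le\ell$ on $[0,y_0]$, $\ell\ge1$ and $\sigma V''(y_0)\le1$, then $\ell^p\ge ay_0-|\beta(0)|-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $\sigma V<\ell$ just to the left of $y_0$. Indeed, if $V''(y_0)=0$, then $\sigma V'''(y_0)=a\ell>0$. Suppose that $\sigma V$ takes the value $\ell$ in $[0,y_0)$, and let $y_1$ be the last such point. Comparing the values of $H$ at $y_1$ and $y_0$ and using \eqref{id}, we get
$$
-\frac12V'(y_1)^2=\int_{y_1}^{y_0}(\ell-\sigma V)\Bigl(\frac\ell2-(\tfrac12-a)\sigma V\Bigr)dy>0,
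$$
which is absurd. In the second case $\sigma\beta(y_0)\le|\beta(0)|+(1-a)\ell y_0$. So \eqref{id} gives $1\ge\sigma V''(y_0)\ge a\ell y_0-\ell^q-|\beta(0)|$, and we divide by $\ell$.
\end{proof}

\begin{lemma}\label{bounded}
Let $V$ solve \eqref{ode} with $|V|\le M$ on $[Y,Z]$, where $Y\ge\max(4,2M^p)$ and $Z\ge Y+1$. Then, on $[Y,Z]$,
\begin{equation}\label{star}
|\beta|\le C_0y^{1-a},\qquad |H|\le C_0y,\qquad F\ge-C_0,
\end{equation}
where $C_0$ depends only on $M$, $Y$ and a bound for $|V'(Y)|+|V''(Y)|$. Moreover, if $c>0$ and $V_c$ is bounded, then $c\in\mathcal C$.
\end{lemma}

\begin{proof}
By \eqref{id}, $|\beta|+|H|+|V''|\lesssim y$, and by interpolation $|V'|\lesssim y$. We have
$$
(y^{a-1}\beta)'=(1-a)y^{a-2}(V''+V^q).
$$
Integrating this, with two integrations by parts in the term $V''$, gives $|\beta|\lesssim y^{1-a}$. Next, $-V''+(y-V^p)V=\beta$ and $y-V^p\ge y/2$. The maximum principle gives $|V|\lesssim y^{-a}+e^{y-Z}$. Hence $\int_Y^Z|V|^{q+1}\lesssim1$, and \eqref{idF} gives $F\ge-C_0$.

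If $V=V_c$ is bounded, it is global, and letting $Z\to\infty$ we get $|V|\lesssim y^{-a}$. By \eqref{ode}, all the derivatives of $V$ grow at most polynomially. Let $j\ge1$ and suppose that \eqref{reg} holds for the orders less than $j$. Differentiating \eqref{ode} $j-1$ times yields
$$
-(V^{(j)})''+(y-qV^p)V^{(j)}=O(y^{1-a-j}).
$$
For large $y$ we compare $\pm V^{(j)}$ with $Cy^{-a-j}+\delta e^y$ and let $\delta\to0$. This gives \eqref{reg} for the order $j$.
\end{proof}

The next lemma describes a stable regime, in which $V$ makes small oscillations about the growing curve $qV^p=3y$. Its proof is an instance of the classical method of averaging.

\begin{lemma}\label{trap}
\begin{enumerate}
\item There is $Y_*>0$ with the following property. If a solution of \eqref{ode} satisfies, at some point $y>Y_*$,
\begin{equation}\label{trapped}
V>0,\qquad qV^p>2y,\qquad |V'|<1,\qquad |V''|<1,
\end{equation}
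then it exists and is positive on $[y,\infty)$.
\item For all large $c$, the solution $V_c$ is global and positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $m=m(y)>0$ is a root of $m^q-ym+\beta=0$ with $k^2:=qm^p-y>0$. Such a root can be continued smoothly as long as $m$ and $k$ stay positive. Put
$$
\zeta=\frac Vm-1,\qquad \nu=\frac{V'}{mk},\qquad \theta=\frac{qm^p}{k^2},\qquad \eps=k^{-3},\qquad r^2=\zeta^2+\nu^2 .
$$
A dot denotes $k^2\frac d{dy}$, the derivative with respect to a new variable $\tau$. From \eqref{id},
$$
\frac{\dot m}m=\mu:=a-(1-a)\zeta,\qquad \frac{2\dot k}k=\gamma:=p\theta\mu-1 .
$$
With $h(\zeta)=((1+\zeta)^q-1-q\zeta)/q$, we obtain the closed system
\begin{align*}
\dot\zeta&=\frac\nu\eps-(1+\zeta)\mu, & \dot\theta&=\theta(p\mu-\gamma),\\
\dot\nu&=-\frac{\zeta+\theta h(\zeta)}\eps-\Bigl(\mu+\frac\gamma2\Bigr)\nu, & \dot\eps&=-\frac32\gamma\eps .
\end{align*}
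We work in the region where $\theta\le3$ and $r+\eps$ is small. There $V>0$, and
\begin{equation}\label{theta}
\gamma=2\theta-1+O(r),\qquad \dot\theta=\theta\,(3-2\theta+O(r)).
\end{equation}
The function $J_0=\frac12r^2+\theta\int_0^\zeta h$ satisfies
$$
\dot J_0=(\tfrac12-a-\theta)\nu^2+(1-2a)\zeta^2-a(\zeta+\theta h)+O(r^3),
$$
and we also have
$$
\frac d{d\tau}(\eps\nu)=-(\zeta+\theta h)+O(\eps r),\qquad
\frac d{d\tau}(\eps\zeta\nu)=\nu^2-\zeta^2+O(r^3+\eps r).
$$
Define
$$
J=J_0-a\eps\nu+\tfrac12(\theta+\tfrac12-a)\eps\zeta\nu+\eps^2 .
$$
Then $J$ is comparable to $r^2+\eps^2$, and
$$
\dot J=\tfrac12(\tfrac32-3a-\theta)r^2+O(r^3+\eps r+\eps^2).
$$
Since $J=\frac12r^2+O(r^3+\eps r+\eps^2)$, there is $\delta_0>0$ such that
\begin{equation}\label{J}
\dot J\le(\tfrac32-2a-\theta)J+C\eps^2\qquad\text{when }J\le\delta_0 .
\end{equation}

Choose $\delta_1$ small, and then $\delta_2$ small. By \eqref{theta} and \eqref{J}, the region
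$$
|\theta-\tfrac32|\le a,\qquad J\le\delta_1,\qquad \eps\le\delta_2
$$
is positively invariant. In it $\gamma\ge1$, so $y=(\theta-1)k^2$ tends to $\infty$ with $\tau$. Now start from a point with $\frac1{10}\le\theta\le\frac52$. We have $\dot J\lesssim J$, and $\theta$ follows the logistic equation in \eqref{theta} up to an error $O(\sqrt J)$. If $J$ is initially small enough, the orbit therefore reaches the invariant region within a bounded time $\tau$. We have proved:
\begin{quote}
$(\ast)$ there is $\delta>0$ such that, if $\frac1{10}\le\theta\le\frac52$ and $r+\eps\le\delta$ at some point, then $V$ exists and is positive everywhere to the right of that point.
\end{quote}

Assume \eqref{trapped} with $y$ large. The function $m\mapsto m^q-ym+\beta$ equals $-V''$ at $m=V$, and its derivative is at least $\frac23y$ where $qm^p\ge\frac53y$. So it has a root with $|m-V|\le2/y$. For this root $1<\theta\le\frac52$ and $k^2\ge\frac23y$, and $r+\eps\le\delta$ if $Y_*$ is large. This proves the first assertion.

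Now let $V=V_c$ with $c>0$. By Lemma \ref{family}, near $y=-\infty$ there is a root with $m/V=1+O(|y|^{-3})$. As $y\to-\infty$ we have $\tau\to-\infty$ and
$$
\theta\to0,\qquad \eps\to0,\qquad r=O(\eps),\qquad \frac{\eps^2}\theta=\frac1{qm^pk^4}\to\frac1{qc^p}.
$$
Decrease $\delta_0$ if necessary. As long as $\theta\le\frac1{10}$ and $J\le\delta_0$, \eqref{theta} and \eqref{J} give
$$
\dot\theta\ge\theta,\qquad \dot\eps\ge\eps,\qquad \frac d{d\tau}\frac J{\eps^2}\le-\frac J{\eps^2}+C .
$$
Since $J/\eps^2$ is bounded near $\tau=-\infty$, it follows that $J\le C\eps^2$, with $C$ independent of $c$. In the same range $\mu>0$, so
$$
\frac d{d\tau}\log\frac{\eps^2}\theta=2-p\mu-2p\theta\mu\le Cr\le C\eps,
$$
and $\int\eps\,d\tau\lesssim1$ because $\dot\eps\ge\eps$. Hence $J\lesssim\eps^2\lesssim c^{-p}$, uniformly in $c$. For large $c$ the orbit thus reaches $\theta=\frac1{10}$ with $r+\eps\le\delta$, and $(\ast)$ applies.
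\end{proof}

The opposite behavior occurs when a solution starts to grow far to the right. It then forms a soliton, and the positive energy of this soliton makes it cross zero. This is where the assumption $p>4$ is decisive.

\begin{lemma}\label{escape}
For each $C_0$ there is $Y_1$ with the following property. Suppose that a solution of \eqref{ode} satisfies $V=1$, $V'\ge0$ and \eqref{star} at a point $y_1\ge Y_1$. Then at some point $y_2>y_1$ it satisfies $V=-1$, $V'<0$, and \eqref{star} with $C_0+1$ in place of $C_0$.
\end{lemma}

\begin{proof}
We let $y_1\to\infty$ and put $M=y_1^{1/p}$ and $k=y_1^{1/2}$. We shall follow $V$ over an interval of length $o(1)$ on which $1\le V\le2M$, and then over an interval of length at most $y_1^{1/3}$ on which $|V|\le1$. On such intervals $\beta$ changes by $o(y_1^{1-a})$ and $H$ by $o(y_1)$. So the first two bounds in \eqref{star} hold throughout, with $C_0+1$. In particular,
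\begin{equation}\label{convex}
G\ge\tfrac34yV\quad\text{and}\quad V''\ge\tfrac12k^2V\qquad\text{wherever }1\le V\le M/2 .
\end{equation}
Thus $V$ increases and reaches $M/2$ at a point $y^*=y_1+O(k^{-1}\log M)$.

Put $v(s)=V(y^*+s/k)/M$. By \eqref{id} and the bounds on $\beta$ and $H$, we have, locally uniformly in $s$,
$$
v''=v-v^q+o(1),\qquad \frac{v'^2}2-\frac{v^2}2+\frac{v^{q+1}}{q+1}=o(1).
$$
Also $v(0)=\frac12$ and $v'(0)>0$. So $v$ converges in $C^1_{loc}$ to a translate of the soliton $Q$, the positive even decaying solution of $Q''=Q-Q^q$. It satisfies $Q<2$. The identities $Q'^2=Q^2-\frac2{q+1}Q^{q+1}$ and $\int Q'^2+Q^2=\int Q^{q+1}$ give
$$
e_0:=\int Q'^2-\frac{2Q^{q+1}}{q+1}=\frac{q-5}{2(q+1)}\int Q^{q+1}>0 .
$$

Fix a small $\delta>0$. After its maximum, $v$ comes down to $\delta$ with negative slope. Let $\hat y$ be the first later point where $V=1$ or $V'=0$. By \eqref{convex}, $\hat y-y_1=O(k^{-1}\log M)$. On the two end portions of $[y_1,\hat y]$ where $v\le\delta$, the function $v$ is monotone, and \eqref{convex} gives $\int v\,ds\le2\int v''ds\lesssim\delta$. Since $M^2k=y_1^{a+1/2}$, \eqref{idF} yields, for $\delta$ small and $y_1$ large,
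$$
F(\hat y)\ge\tfrac12e_0\,y_1^{a+1/2}.
$$
At a critical point with $1\le V\le M/2$, \eqref{convex} gives $F=\frac{2y}{q+1}V^{q+1}-G^2<0$. Hence $V(\hat y)=1$ and $V'(\hat y)<0$.

As long as $|V|\le1$ and $y\le\hat y+y_1^{1/3}$, we have $F'\ge-C$, and so $F\ge\frac14e_0y_1^{a+1/2}$. We also have $y|V|\le|G|+|\beta|$ and $|G|\le2y$, whence
$$
y|V|^{q+1}\lesssim G^2/y+y^{-1-2a}.
$$
Therefore $F\le yV'^2+|V'|+1$, which forces $|V'|\ge y_1^{-1/4}$. So $V$ decreases to $-1$ within a distance $2y_1^{1/4}$, and $F>0$ at that point.
\end{proof}

The last lemma shows that, as $c$ varies, a crossing cannot disappear at infinity without producing a profile.

\begin{lemma}\label{count}
Let $L\ge1$ and $b>0$. There is $Y_2=Y_2(L,b)$ with the following property. Let $I\subset(0,\infty)\setminus\mathcal C$ be an interval and let $y_0:I\to[Y_2,\infty)$ be continuous. Assume that for every $c\in I$ we have $y_0(c)<y_c$ and $|\beta(0)|\le b$, and that at $y_0(c)$
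$$
V_c>-L,\qquad\text{and either }V_c<L\text{ or }V_c'\ne0 .
$$
Then either all or none of the $V_c$, $c\in I$, take the value $-L$ after $y_0(c)$. If all do, the first such point $z(c)$ is continuous in $c$, and $V_c'(z(c))<0$. For odd $q$ the same holds for the family $-V_c$.
\end{lemma}

\begin{proof}
Since $aq>2$, we can choose $Y_2>Y_*$ so that
\begin{equation}\label{Y2}
ay-b-1>\max(L^p,\,2y/q)\qquad\text{for }y\ge Y_2 .
\end{equation}
Let $O$ be the set of $c\in I$ for which $z(c)$ exists. If $V_c'(z(c))=0$, then $V_c''(z(c))\ge0$, and Lemma \ref{record} with $\sigma=-1$ contradicts \eqref{Y2}. So the crossing is transversal, $O$ is open in $I$, and $z$ is continuous on $O$.

Call a point $y\ge y_0(c)$ a \emph{crest} if $V_c\ge L$, $V_c'=0$ and $V_c''\le0$ there. By Lemma \ref{record} and \eqref{Y2}, $V_c>L$ and $qV_c^p>2y$ at a crest. Thus a degenerate crest, that is, one with $V_c''=0$, satisfies \eqref{trapped}. For $c\in O$, Lemma \ref{trap} shows that the crests in $[y_0(c),z(c)]$ are nondegenerate. They are not endpoints of this interval. Their number is therefore finite and locally constant on $O$.

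Suppose that $O$ is neither empty nor all of $I$. Some component of $O$ then has an endpoint $\bar c\in I\setminus O$. The solution $V=V_{\bar c}$ stays above $-L$ after $y_0(\bar c)$, so it is global, and $z(c)\to\infty$ as $c\to\bar c$ in $O$. It does not satisfy \eqref{trapped} at any point after $y_0(\bar c)$. Indeed \eqref{trapped} is an open condition, and otherwise the nearby solutions would never reach $-L$. So the crests of $V$ are nondegenerate, and any finite number of them persist for nearby $c$. As the number of crests is constant on the component, $V$ has finitely many crests.

Since $\bar c\notin\mathcal C$, Lemma \ref{bounded} shows that $V$ is unbounded above. Beyond its last crest there is a point where $V>L$ and $V'>0$. From there on $V'$ stays positive, and $V\to\infty$. We must have $\liminf V'=0$. Otherwise $V$ would grow at least linearly, and \eqref{id} would give $V''\to-\infty$. Take a large $y_1$ with $V'(y_1)<\frac14$, and minimize $V'+\frac14(y-y_1)^2$ over $|y-y_1|\le1$. The minimum is interior, and there $|V'|<1$ and $|V''|<1$. At this point $V$ is at least as large as its earlier values. So the second part of Lemma \ref{record} and \eqref{Y2} give \eqref{trapped}, a contradiction.
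\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Suppose that $\mathcal C$ is finite, and let $c_0$ be the largest element of $\mathcal C\cup\{0\}$. Fix $Y\ge4$ such that $|V_{c_0}|<\frac12$ on $[Y,\infty)$. For $c>c_0$ the solution $V_c$ is unbounded. So for $c$ close to $c_0$ there is a first point $y_1(c)>Y$ where $|V_c|=1$, and $y_1(c)\to\infty$ as $c\downarrow c_0$. By Lemma \ref{bounded}, \eqref{star} holds at $y_1(c)$ with $C_0$ independent of $c$.

\medskip\noindent\emph{The case of even $q$.} Let $\mathcal B$ be the set of $c>c_0$ for which $V_c$ is unbounded below. Consider the conditions
\begin{equation}\label{cone}
V<0,\qquad V'<0,\qquad V''<0,\qquad y-qV^p>0 .
\end{equation}
They imply $V'''<0$. As $p$ is odd, they persist once they hold, and they force $V$ to be unbounded below. Conversely, let $c\in\mathcal B$ and $Y_0<y_c$. For large $L$, let $z$ be the first point after $Y_0$ where $V_c=-L$. By \eqref{id},
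$$
V_c''(z)\le-L^q+|Y_0|L+|\beta(Y_0)|<0,
$$
so \eqref{cone} holds just after $z$. Hence $\mathcal B$ is open.

For $c$ close to $c_0$, either at $y_1(c)$ or at the point given by Lemma \ref{escape}, we have $V_c=-1$, $V_c'\le0$ and $V_c''=-y-1-\beta<0$. Thus $\mathcal B$ contains an interval $(c_0,c_0+\delta)$. By Lemma \ref{trap} it contains no large $c$. So $\mathcal B$ has a boundary point $\bar c>c_0$, and $V_{\bar c}$ is bounded below and global. Take $L\ge1$ with $\inf V_{\bar c}>-L$, and a large constant $y_0$ with $V_{\bar c}'(y_0)\ne0$. Lemma \ref{count}, applied on a small interval around $\bar c$, shows that no nearby $V_c$ reaches $-L$ after $y_0$. This contradicts $\bar c\in\partial\mathcal B$.

\medskip\noindent\emph{The case of odd $q$.} Now every $V_c$ is global, and $-V$ solves \eqref{ode} whenever $V$ does. Fix $c^*\ge c_0$. Choose a large $y_0$ at which $|V_{c^*}|<1$ or $V_{c^*}'\ne0$, and let $I$ be the intersection of $(c_0,\infty)$ with a small interval around $c^*$. One of the families $\pm V_c$ satisfies the hypotheses of Lemma \ref{count} on $I$, with $L=1$. For this family, let $z_1$ be the first point after $y_0$ where the value $-1$ is taken, $z_2$ the first point after $z_1$ where the value $1$ is taken, and so on. Applying Lemma \ref{count} repeatedly, with alternating signs, we see that the number $n\le\infty$ of these points is constant on $I$.

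This number is infinite exactly when $V_c$ takes both values $\pm1$ at arbitrarily large points. That property is therefore locally constant on $(c_0,\infty)$. It fails for large $c$ by Lemma \ref{trap}, so it fails for all $c>c_0$. Taking $c^*=c_0$, we find that $n$ is a finite constant on an interval $(c_0,c_0+\delta)$. But for any given $j$ and for $c$ close enough to $c_0$, Lemma \ref{escape} can be applied $j$ times in a row, starting at $y_1(c)$ and alternating between $V_c$ and $-V_c$. So $n\to\infty$ as $c\downarrow c_0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{th1}}

Let $V$ be any nonzero regular profile, and let $U$, $\Phi$ and $u_0$ be as in the statement. We fix $\kappa$ as in Lemma \ref{linear}. Constants may depend on $V$ and $u_0$. We solve the equation from times tending to $0$ and pass to the limit, a method which goes back to Merle \cite{M}. The first step is to localize $U$.

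\begin{lemma}\label{approx}
There is a smooth function $A$ on $(0,1]\times\R$, with $x$-support in a fixed compact set and equal to $U$ for $x$ in a fixed neighborhood of $0$, such that $A(t)\to u_0$ in $L^2$ as $t\to0$ and, for every $j\ge0$,
$$
|\partial_x^jA|\lesssim(\lambda+|x|)^{-a-j},\qquad |R(t)|_2+\Bigl|\frac d{dt}E(A(t))\Bigr|\lesssim t^j,
$$
where $R=A_t+A_{xxx}+(A^q)_x$.
\end{lemma}

\begin{proof}
For $x\ne0$, let $u_j$ be the value of $\partial_t^ju$ at $t=0$ computed formally from \eqref{KdV}. It is a differential polynomial in $u_0$, and it equals $\partial_t^jU(0,\cdot)$ near the origin, on the interval where $u_0=\Phi$. Let $\chi$ be a smooth cutoff supported in that interval and equal to $1$ near $0$. By Borel's lemma there is a smooth $g(t,x)$, with $x$-support in a compact subset of $\R\setminus\{0\}$, such that $\partial_t^jg(0,\cdot)=(1-\chi)u_j$ for all $j$.

Put $A=\chi U+g$. Then $R$ is smooth up to $t=0$, has $x$-support in a compact subset of $\R\setminus\{0\}$, and vanishes to infinite order at $t=0$. Since $\frac d{dt}E(A)=-\int(A_{xx}+A^q)R$, all the assertions follow.
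\end{proof}

The function $G=V''+V^q$ does not vanish identically. Otherwise $aV+yV'=G'=0$, which has no nonzero smooth solution on $\R$. Fix $\psi\in C_c^\infty(\R)$ with $|\psi|_2=1$ and $\int G\psi>0$. We consider the smooth solutions of the equation in \eqref{KdV} defined by
\begin{equation}\label{data}
\tilde u(t_0)=\tilde A(t_0)+\eps\psi,\qquad \eps\ge0,
\end{equation}
and we write $w=u-A$ and $N(t)=|\tilde w(t)|_2$. The instability is contained in estimate \eqref{eps} below.

\begin{lemma}\label{apriori}
There are $\eta_0,T_0\in(0,1)$ and $C_1\ge1$ with the following property. Suppose that the solution defined by \eqref{data} exists on $[t_0,t_1]\subset(0,T_0]$ and that $N\le\eta_0$ there. Then
\begin{equation}\label{eps}
\eps\lesssim(t_0/t_1)^{(1+2a)/3},
\end{equation}
and on $[t_0,t_1]$
\begin{gather}
|\tilde w_y|_2^2\lesssim N+t,\qquad |\tilde w|_\infty^2\lesssim N,\label{H1}\\
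N(t)\le(t/t_0)^{C_1}\eps+C_1t .\label{gron}
\end{gather}
Moreover, for any smooth $\varphi(x)$ which is bounded with its derivatives,
\begin{equation}\label{kato}
\frac d{dt}\int\varphi w^2+3\int\varphi'w_x^2\le C\int\Bigl(|\varphi'''|+\frac{|\varphi'|}{t^{2/3}}+\frac{|\varphi|}{t\langle x/\lambda\rangle}\Bigr)w^2+2\int|\varphi Rw| .
\end{equation}
\end{lemma}

\begin{proof}
Note that $\eps=N(t_0)\le\eta_0$. As long as $|\tilde w|_\infty\le1$, Taylor's formula gives
\begin{equation}\label{energy}
\lambda^{1+2a}\bigl(E(u)-E(A(t))\bigr)=\frac12|\tilde w_y|_2^2-\int(\tilde A_{yy}+\tilde A^q)\tilde w+O(N^2).
\end{equation}
The function $\tilde A_{yy}+\tilde A^q$ is bounded in $L^2$. If $T_0$ is small, it equals $G$ on the support of $\psi$. For small $\eta_0$, \eqref{energy} at $t=t_0$ therefore gives
$$
E(u)\le E(A(t_0))-\frac\eps2\,\lambda(t_0)^{-1-2a}\int G\psi .
$$
The energy of $u$ is conserved, and $|E(A(t))-E(A(t_0))|\lesssim t$. Inserting this in \eqref{energy} at time $t$, we obtain
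$$
|\tilde w_y|_2^2+\eps\,(t/t_0)^{(1+2a)/3}\lesssim N+t .
$$
In particular $|\tilde w|_\infty^2\le N|\tilde w_y|_2\lesssim N$, so $|\tilde w|_\infty\le\frac12$ if $\eta_0$ is small. By continuity the condition $|\tilde w|_\infty\le1$ holds on all of $[t_0,t_1]$. This proves \eqref{eps} and \eqref{H1}.

Put $D=(A+w)^q-A^q$ and $P=\int_0^w((A+\sigma)^q-A^q)\,d\sigma$. Then $w_t+w_{xxx}+D_x=-R$ and $P_x=w_xD+A_x(D-qA^pw)$. As in \cite{Ka}, the left side of \eqref{kato} equals
$$
\int\varphi'''w^2+2\int\varphi'(wD-P)-2\int\varphi A_x(D-qA^pw)-2\int\varphi Rw .
$$
Since $|A|+|w|\lesssim\lambda^{-a}$ and $|A_x|\lesssim\lambda^{-a-1}\langle x/\lambda\rangle^{-1}$, we get \eqref{kato}. With $\varphi=1$ this gives $\frac d{dt}|w|_2\le Ct^{-1}|w|_2+|R|_2$. As $|R|_2\lesssim t^j$ for some $j>C+1$, Gronwall's lemma yields \eqref{gron}.
\end{proof}

We decrease $T_0$ so that $C_1T_0\le\eta_0/8$. The next step is to tune $\eps$ so that the perturbation reaches a prescribed size, and to show that it does so at a time comparable to the final one.

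\begin{pro}\label{tune}
Let $\eta\in[\eta_0/4,\eta_0/2]$.
\begin{enumerate}
\item For $0<t_0<T\le T_0$ there is $\eps>0$ such that the solution defined by \eqref{data} exists on $[t_0,T]$ and
\begin{equation}\label{max}
\max_{t_0\le t\le T}(T/t)^\kappa N(t)=\eta .
\end{equation}
\item Let $0<t_n<T_n\le T_0$ with $t_n/T_n\to0$. Let $u_n$ be such a solution on $[t_n,T_n]$, and let $\tau_n$ be a time at which the maximum is attained. Then $\liminf\tau_n/T_n>0$.
\end{enumerate}
\end{pro}

\begin{proof}
Consider the set of $\eps\ge0$ for which the solution exists on $[t_0,T]$ and the maximum in \eqref{max} is less than $\eta$. It is open in $[0,\infty)$ by continuous dependence. It contains $0$, by \eqref{H1}, \eqref{gron} and a continuity argument. It does not contain $\eta(t_0/T)^\kappa$. Let $\eps$ be the smallest nonnegative number outside this set. By continuous dependence, the corresponding solution satisfies $N\le\eta(t/T)^\kappa$ for as long as it exists in $[t_0,T]$. By \eqref{H1} it stays bounded in $H^1$, so it exists up to $T$. This gives \eqref{max}.

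For the second assertion, \eqref{eps} and $\kappa<(1+2a)/3$ imply that $(T_n/t_n)^\kappa\eps_n\to0$. By \eqref{gron},
$$
\eta\le(\tau_n/t_n)^{C_1}(T_n/t_n)^\kappa\eps_n+\eta/2 .
$$
Hence $\tau_n/t_n\to\infty$. Suppose that $\tau_n/T_n\to0$ along a subsequence, and put
$$
\delta_n=\eta(\tau_n/T_n)^\kappa,\qquad W_n=\delta_n^{-1}S_{\tau_n}w_n .
$$
The functions $W_n$ are defined on time intervals which exhaust $(0,\infty)$, and
\begin{equation}\label{Wn}
|\tilde W_n(t)|_2\le t^\kappa,\qquad |\tilde W_n(1)|_2=1 .
\end{equation}
By scaling, $W_n$ satisfies \eqref{kato} with $R$ replaced by $\delta_n^{-1}\tau_nS_{\tau_n}R$. This term tends to $0$ in $L^2$, locally uniformly in time, because $\tau_n\to0$ and $\delta_n\ge\eta\tau_n^\kappa$. Taking $\varphi=\arctan x$, we see that $W_n$ is bounded in $L^2_{loc}((0,\infty);H^1_{loc})$. By the equation, $\partial_tW_n$ is bounded in $H^{-3}$, locally in time. So a subsequence converges in $L^2_{loc}((0,\infty)\times\R)$ to some $W$.

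On any compact set, $S_{\tau_n}A=U$ for large $n$. Also $|\delta_nW_n|_\infty\to0$ locally uniformly in time, by \eqref{H1}. Hence $W$ solves \eqref{lin}, and Lemma \ref{linear} gives $W=0$. Now integrate \eqref{kato} with $\varphi=1$ over $[\frac12,1]$. The weight $\langle x/\lambda\rangle^{-1}$ tends to zero at infinity, so
$$
|W_n(1)|_2^2\le|W_n(\tfrac12)|_2^2+o(1).
$$
This contradicts \eqref{Wn}, since $|W_n(t)|_2=\lambda^{s_c}|\tilde W_n(t)|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
A nonzero regular profile exists by Theorem \ref{th3}. Fix $\eta\in[\eta_0/4,\eta_0/2]$, take $T_n=T=T_0$ and $t_n\to0$, and let $u_n$ be given by Proposition \ref{tune}. By \eqref{H1}, $u_n$ is bounded in $H^1$, and $\partial_tu_n$ in $H^{-2}$, on compact subintervals of $(0,T]$. A subsequence converges weakly in $H^1$, and locally uniformly in $x$, both locally uniformly in time. The limit $u=A+w$ solves the equation for $t>0$, and
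\begin{equation}\label{limit}
|\tilde w(t)|_2\le\eta(t/T)^\kappa,\qquad |\tilde w_y(t)|_2^2\lesssim t^\kappa .
\end{equation}
With Lemma \ref{approx}, this gives the third property of the theorem, and shows that $u(t)\to u_0$ in $L^2$ as $t\to0$.

Since $(u^q)_x\in L^\infty_{loc}((0,T];L^2)$, Duhamel's formula shows that $u$ is continuous in $L^2$, with $\frac d{dt}|u|_2^2=-2\int u(u^q)_x=0$. Thus
$$
|u(t)|_2=|u_0|_2=\lim|u_n(t_n)|_2=\lim|u_n(t)|_2 .
$$
So $u_n\to u$ strongly in $L^2$, and by interpolation in $H^{1/2}$, locally uniformly on $(0,T]$. By continuous dependence in $H^{1/2}$, near any time $t_*>0$ the function $u$ coincides with the solution issued from $u(t_*)\in H^1$. So $u$ is an $H^1$ solution on $(0,T]$.

The strong convergence and the second part of Proposition \ref{tune} show that
$$
\max_{0<t\le T}(T/t)^\kappa|\tilde u(t)-\tilde A(t)|_2=\eta .
$$
Different values of $\eta$ therefore give different solutions. Being $H^1$ solutions, they differ at every positive time.

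The pointwise bounds on $A$ and $A_x$ give $|A(t,\cdot+h)-A(t)|_2\lesssim|h|^{s_c}$, so $A$ is bounded in $B^{s_c}_{2,\infty}$. By \eqref{limit},
\begin{equation}\label{crit}
\|w(t)\|_{\dot H^{s_c}}\le|\tilde w|_2^{1-s_c}|\tilde w_y|_2^{s_c}\to0\quad\text{as }t\to0 .
\end{equation}
So $u$ is bounded in $B^{s_c}_{2,\infty}$. As $u\in C([0,T];L^2)$, the first property follows by interpolation.

It remains to prove smoothness. The weight $\varphi=e^x/(1+\delta e^x)$, $\delta>0$, satisfies $|\varphi'''|\le\varphi'\le\varphi$. Hence
$$
\frac d{dt}\int\varphi u_n^2=-3\int\varphi'(\partial_xu_n)^2+\int\varphi'''u_n^2+\frac{2q}{q+1}\int\varphi'u_n^{q+1}\le Ct^{-2/3}\int\varphi u_n^2 .
$$
The functions $u_n(t_n)$ are bounded in $L^2$ and supported in a fixed compact set, and $t^{-2/3}$ is integrable. Letting $n\to\infty$ and $\delta\to0$, we get $\int e^xu(t)^2dx\lesssim1$. The result of \cite{ILP} recalled in Section 2 shows that $u$ is smooth for $t>0$.
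\end{proof}

\begin{proof}[Proof of Corollary \ref{co}]
Let $s\ge s_c$. For small $\sigma>0$, the function $u(\sigma+\cdot)$ is given by the $H^s$ flow from $u(\sigma)$ on a time interval independent of $\sigma$. Letting $\sigma\to0$, we see that $u$ is given near $t=0$ by the flow from $u_0$. This determines $u$ on $[0,T]$.

Let $0\le s<s_c$, and let $\chi$ be a smooth cutoff equal to $1$ near $0$. Then $C_c^\infty(\R\setminus\{0\})$ is dense in $H^s$, and $\|\chi(\cdot/r)\Phi\|_{H^s}\lesssim r^{s_c-s}$ for $r\le1$. So the data of Theorem \ref{th1} are dense in $H^s$.
\end{proof}

\section{Proof of Theorem \ref{th2}}

Choose any $u_0$ as in Theorem \ref{th1} and apply Proposition \ref{tune} with a fixed $\eta$, with $T_n\to0$ and with $t_n=T_n^2$. Along a subsequence, $\sigma_n=\tau_n/T_n$ tends to some $\sigma_0\in(0,1]$. The functions $v_n=S_{T_n}w_n$ are defined on $[T_n,1]$. By \eqref{max} and \eqref{H1},
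$$
|\tilde v_n(t)|_2\le\eta t^\kappa,\qquad |\tilde v_n(\sigma_n)|_2=\eta\sigma_n^\kappa,\qquad |\partial_y\tilde v_n(t)|_2^2\lesssim t^\kappa .
$$
As in the previous section, a subsequence converges weakly in $H^1$ for each $t$, and locally uniformly on $(0,1]\times\R$, to a function $w$. On any compact set, $S_{T_n}A=U$ for large $n$. Hence $U+w$ solves the equation for $t>0$.

The function $w$ belongs to $L^\infty_{loc}((0,1];H^1)$, and it is continuous in $L^2$ by Duhamel's formula. It satisfies \eqref{limit} with $T=1$, hence \eqref{crit}. Therefore $w\in C([0,1];H^{s_c})$ with $w(0)=0$, and the initial value of $U+w$ is $\Phi$.

Suppose that $w=0$. The rescaled form of \eqref{kato} with $\varphi=1$ then gives
$$
|v_n(\sigma_n)|_2^2\le|v_n(\sigma_0/2)|_2^2+o(1).
$$
This contradicts the first two relations above. So $w(t_*)\ne0$ for some $t_*\in(0,1)$.

For $\tau\in(t_*,1]$, the function $S_\tau(U+w)=U+S_\tau w$ is a solution with the same initial value and the same regularity. It is not self-similar, because $\tilde w(\tau t)$ tends to $0$ with $t$ without vanishing identically. Finally, suppose that $S_\tau w=S_{\tau'}w$ on $(0,1]$ with $t_*<\tau<\tau'\le1$. Then $\tilde w(t_*)=\tilde w((\tau/\tau')^jt_*)$ for all $j\ge0$, and letting $j\to\infty$ gives $w(t_*)=0$, which is false. So these solutions are pairwise distinct. \hfill$\Box$

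\end{document}
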